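\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}

\title[Polynomial curves in linear groups]{Polynomial curves in linear groups: maximal and pointwise ergodic theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

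\begin{abstract}
We study averages along a curve with polynomial entries in a closed subgroup $G$ of $\SL_n(\R)$. For \emph{every} measure-preserving action of $G$, we prove that these averages satisfy a maximal inequality on $L^p$, $p>1$, and converge almost everywhere. This was known when the curve generates a nilpotent group. Here the group need not be amenable and no spectral gap is assumed. For a large class of actions, including the action of $G$ on itself and all actions of $\SL_n(\R)$ with $n\ge 3$, we also treat singular integrals and several variables, with bounds which do not depend on the coefficients of the polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a closed subgroup of $\SL_n(\R)$, acting on the right by measure-preserving transformations of a $\sigma$-finite measure space $X$. A map $\Gamma:\R^k\to G$ whose matrix entries are polynomials gives rise to the maximal and singular Radon transforms
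\[
M_\Gamma f(x) \ = \ \sup_{r>0}\, \frac{1}{|B_r|}\int_{B_r} |f(x\Gamma(t))|\,dt, \qquad
H_{\Gamma,K} f(x) \ = \ \int_{\R^k} f(x\Gamma(t))\,K(t)\,dt .
\]
Here $B_r=\{|t|\le r\}$ and $K$ is a smoothly truncated Calder\'on-Zygmund kernel,
\begin{equation}\label{kernel}
K(t) \ = \ \sum_{j\in{\mathcal F}} 2^{-jk}\kappa_j(2^{-j}t),
\end{equation}
where ${\mathcal F}\subset\Z$ is finite and the $\kappa_j$ have mean zero and lie in a fixed bounded subset of $C^\infty_0(B_1)$. All bounds will be independent of ${\mathcal F}$. We normalise $\Gamma(0)=I$ throughout, which only changes the operators by an isometry.

The abelian case is classical; see \cite{SW}. Its extension to nilpotent groups follows from the work of Christ and of Ricci and Stein, by lifting to a free nilpotent group.

\begin{theorem*}[Christ \cite{Ch}, Ricci-Stein \cite{RS}]
Suppose that $G$ is a connected group of unipotent matrices and $X=G$. Then $M_\Gamma$ and $H_{\Gamma,K}$ are bounded on $L^p(G)$ for $1<p<\infty$, uniformly over all $\Gamma$ of a given degree.
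\end{theorem*}

Calder\'on's transference principle \cite{Ca} carries this over to every action of such a group. Nilpotence is also the standing hypothesis in the ergodic theory of polynomial averages. See \cite{A} for flows, and \cite{IMMS} and \cite{Step} for the extension of Bourgain's discrete theorem \cite{Bou} to step two and to arbitrary step. For two transformations generating a solvable group, even norm convergence of the ergodic averages studied in \cite{BL} can fail.

However a polynomial curve need not generate a nilpotent group. Any product $u_1(P_1(t))\cdots u_l(P_l(t))$, where the $u_i$ are unipotent one-parameter subgroups and the $P_i$ are polynomials, is such a curve, and already
\begin{equation}\label{example}
\Gamma(t) \ = \ \begin{pmatrix}1&0\\ t&1\end{pmatrix}\begin{pmatrix}1&t\\ 0&1\end{pmatrix}
\end{equation}
generates $\SL_2(\R)$. These are the polynomial trajectories of Shah \cite{Sh}, who used Ratner's theorems to prove that they equidistribute in homogeneous spaces of finite volume. Shah's theorem concerns continuous functions on those particular spaces. As far as we know, it has remained open whether Birkhoff's theorem holds along such curves for general actions and $L^p$ functions. Transference is not available, since the group need not be amenable, and repeated differencing does not trivialise $\Gamma$. The known ergodic theorems for arbitrary actions of semisimple groups, such as \cite{MNS}, concern spherical and ball averages, which are very different from averages along a curve.

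Our main result answers this question for every linear group.

\begin{theorem}\label{main}
Let $\Gamma:\R\to G$ be a polynomial curve with $\Gamma(0)=I$. For every measure-preserving action of $G$ and every $1<p<\infty$,
\begin{equation}\label{max}
\|M_\Gamma f\|_{L^p(X)} \ \le \ C_{p,\Gamma}\,\|f\|_{L^p(X)} .
\end{equation}
Moreover, for every $f\in L^p(X)$ the averages
\[
{\mathcal A}^\Gamma_T f(x) \ = \ \frac1T\int_0^T f(x\Gamma(t))\,dt
\]
converge almost everywhere and in norm as $T\to\infty$. The limit is $E_\Gamma f$, where $E_\Gamma$ is the extension to $L^p$ of the orthogonal projection onto the functions fixed by every $\Gamma(t)$.
\end{theorem}

Polynomials cannot be replaced by rational functions here. If $\Gamma(t)$ is diagonal with entries $(1+t^2)^{\pm1}$ and the positive diagonal group acts on itself, then $M_\Gamma$ maps the characteristic function of a long interval to a function which is bounded below on a half-line.

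Under a spectral hypothesis we recover the full strength of the nilpotent theorem. Write $\pi(g)f(x)=f(xg)$, and let $\pi_0$ be the restriction of $\pi$ to the orthogonal complement of the $G$-invariant functions in $L^2(X)$. We call the action \emph{tempered of order $\ell$} if $(\pi_0\otimes\overline{\pi_0})^{\otimes\ell}$ embeds in a multiple of the right regular representation $\lambda$ of $G$. The action of any $G$ on itself, with right Haar measure, is tempered of order $1$. If $G$ is a connected simple Lie group with Kazhdan's property (T), then all its actions are tempered of an order which depends only on $G$. This is a theorem of Cowling \cite{Co}; see also \cite{N}.

\begin{theorem}\label{uniform}
Suppose that the action of $G$ is tempered of order $\ell$. For $1<p<\infty$ and all polynomial maps $\Gamma:\R^k\to G$ of degree at most $d$,
\[
\|M_\Gamma f\|_{L^p(X)}+\|H_{\Gamma,K}f\|_{L^p(X)} \ \le \ C\,\|f\|_{L^p(X)},
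\]
where $C$ depends only on $n,k,d,\ell,p$ and the bounds for the $\kappa_j$. In particular this holds on $L^p(G)$ for every closed subgroup $G$, and for every action of $\SL_n(\R)$ when $n\ge3$.
\end{theorem}

We do not know whether the conclusion of Theorem \ref{uniform} holds for all actions of all linear groups.

The proof of Theorem \ref{main} removes unipotent factors from the right of $\Gamma$, one at a time. An oscillatory estimate allows us to replace each factor by an average over a nilpotent group, and an algebraic argument shows that the factor can be chosen to lower a discrete invariant of the curve. For the latter we adapt the use of shearing transformations and the Jacobson-Morozov theorem in the reduction theory of meromorphic differential equations; see Babbitt and Varadarajan \cite{BV}.

{\bf Notation} Measure spaces are standard and actions are jointly measurable, so $\pi$ is strongly continuous on $L^p$ for $p<\infty$. We put $\pi(\mu)=\int\pi(g)\,d\mu(g)$ for a measure $\mu$ on $G$. Norms without a subscript are Euclidean or $L^2$ norms, or the corresponding operator norms. We write $A\lesssim B$ for $A\le CB$. In the proof of Theorem \ref{main} the constant may depend on $\Gamma$ but not on the action. In Propositions \ref{local} and \ref{radius} and in the proof of Theorem \ref{uniform} it depends only on the quantities listed in that theorem.

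\section{The work of Stein and Street and further results}\label{stein-street}

Small scales are governed by the local theory of Radon transforms developed in \cite{CNSW}. We need the real-analytic version, which has no curvature hypothesis; see Section 5 of \cite{SS}.

\begin{theorem*}[Stein-Street \cite{SS}]
Let $\gamma_t(y)$ be real-analytic near $(0,y_0)\in\R^k\times\R^N$, with values in $\R^N$ and $\gamma_0(y)\equiv y$, and let $1<p<\infty$. There are $a>0$ and a neighbourhood $V$ of $y_0$ such that
\[
\sup_{r\le a}\, r^{-k}\!\int_{B_r}|f(\gamma_t(y))|\,dt \quad{\rm and}\quad \int f(\gamma_t(y))K(t)\,dt
\]
define bounded operators from $L^p(\R^N)$ to $L^p(V)$, for every kernel \eqref{kernel} in which the sum is taken over all $j$ with $2^j\le a$.
\end{theorem*}

By the closed graph theorem the bound is uniform over bounded families $\{\kappa_j\}$, and hence over finite subsums. We measure the size of $\Gamma$ at scale $r$ by
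\[
\rho(r) \ = \ \inf_{g\in\GL_n(\R)}\ \sup_{t\in B_r}\,\|g^{-1}\Gamma(t)g-I\| .
\]
The polynomial $g^{-1}\Gamma g-I$ has no constant term, so equivalence of norms gives
\begin{equation}\label{growth}
\rho(r) \ \lesssim \ (r/R)\,\rho(R) \qquad {\rm for} \ \ r\le R .
\end{equation}

\begin{proposition}\label{local}
There is $\rho_0=\rho_0(n,k,d,p)>0$ with the following property. If $\rho(r)<\rho_0$, then the parts of $M_\Gamma$ and $H_{\Gamma,K}$ which involve only scales at most $r$ are bounded on $L^p(X)$, uniformly in $\Gamma$, $G$ and the action.
\end{proposition}

\begin{proof}
It suffices to treat finitely many dyadic scales. Let $\Gamma_c(t)=I+\sum_{0<|\alpha|\le d}c_\alpha t^\alpha$ with arbitrary matrix coefficients, and apply the Stein-Street theorem to $\gamma_t(x,c)=(x\Gamma_c(t),c)$ near $(I,0)$. Testing on functions $f(x)\varphi(c)$ and letting $\varphi$ concentrate at a point gives a bound for each small $c$, uniformly in $c$. The resulting operators commute with left translations and involve only right translations by a fixed compact set. Hence they are uniformly bounded on $L^p(\GL_n(\R))$.

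If $\rho_0$ is small and $\rho(r)<\rho_0$, then $g^{-1}\Gamma(rt/a)g=\Gamma_c(t)$ for some $g$ and some small $c$. So our operators are uniformly bounded on $L^p(\GL_n(\R))$ and, on decomposing into cosets $yG$, on $L^p(G)$ with right Haar measure.

Let ${\mathcal B}=\{x:\|x\|,\|x^{-1}\|\le2\}$ and $\Omega=G\cap g{\mathcal B}g^{-1}$, so that $\Gamma(B_r)\subset\Omega$. Choose a neighbourhood ${\mathcal B}'$ of $I$ with ${\mathcal B}'{\mathcal B}'^{-1}\subset{\mathcal B}$, and cover ${\mathcal B}^2$ by $C_n$ right translates of ${\mathcal B}'$. Then $\Omega^2$ is covered by $C_n$ right $G$-translates of $\Omega$, whence $|\Omega^2|\le C_n|\Omega|$. Following \cite{Ca}, we apply the $L^p(G)$ bound to $h\mapsto f(xh){\bf 1}_{\Omega^2}(h)$, restrict the result to $\Omega$ and integrate in $x$.
\end{proof}

Theorem \ref{uniform} also gives a global, uniform bound for a class of euclidean Radon transforms with variable coefficients.

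\begin{corollary}\label{affine}
Let $n\ge 2$, and let $A:\R^k\to\SL_n(\R)$ and $b:\R^k\to\R^n$ be polynomial maps of degree at most $d$. The maximal and singular Radon transforms along $\gamma_t(x)=xA(t)+b(t)$ are bounded on $L^p(\R^n)$ for $1<p<\infty$, uniformly in $A$ and $b$.
\end{corollary}

To see this, let $\SL_{n+1}(\R)$ act on $\R^{n+1}$, take the map $(x,c)\mapsto(xA(t)+c\,b(t),c)$, and test on the functions $f(x/c){\bf 1}_{[1,2]}(c)$.

\section{Initial reductions for the proof of Theorem \ref{main}}\label{reductions}

In this section $k=1$. By Proposition \ref{local} and \eqref{growth}, only the scales $r\ge1$ remain to be treated in \eqref{max}. We work with the polynomial
\[
W(t) \ = \ t\,\Gamma(t)^{-1}\Gamma'(t) \ = \ \sum_{i\ge1}t^iA_i ,
\]
whose coefficients lie in the Lie algebra of $G$.

\subsection{The slope of a curve}
Given a basis of $\R^n$, form the directed graph on $\{1,\dots,n\}$ which has an edge from $b$ to $a$, of length $\deg W_{ab}$, whenever $W_{ab}\not\equiv0$. Loops are allowed. Consider the largest mean edge length of a cycle, taken to be $0$ if there are no cycles. This is a non-negative multiple of $1/q$, where $q=n!$. Its minimum over all bases is the \emph{slope} $D=D(\Gamma)$.

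Fix a minimising basis. Let $w_a\in q^{-1}\Z$ be the largest value of $\sum({\rm length}-D)$ over the edges of a path ending at $a$, the empty path included. This is finite because no cycle has positive sum. Then
\begin{equation}\label{degrees}
\deg W_{ab} \ \le \ D+w_a-w_b .
\end{equation}
We grade $\R^n$ by giving the $a$th basis vector degree $w_a$, so that the $(a,b)$ matrix entry has degree $w_a-w_b$. Let $[Z]_m$ be the homogeneous component of degree $m$ of a matrix $Z$, and say that $Z$ has \emph{order at least $m$} if its components of lower degree vanish. Put $\delta_T={\rm diag}(T^{-w_a})$. For such a $Z$ we have $T^m\delta_TZ\delta_T^{-1}\to[Z]_m$ as $T\to\infty$. By \eqref{degrees}, $A_i$ has order at least $i-D$, and so
\[
T^{-D}\delta_TW(T)\delta_T^{-1} \ \longrightarrow \ N \ := \ \sum_i N_i, \qquad N_i=[A_i]_{i-D}.
\]

We claim that \emph{$N$ is nilpotent when $D>0$}. Indeed, $(t\,d/dt)^j\,\Gamma=\Gamma W_j$, where $W_0=I$ and $W_{j+1}=WW_j+tW_j'$. By induction $\deg(W_j)_{ab}\le jD+w_a-w_b$ and, since $D>0$, $T^{-jD}\delta_TW_j(T)\delta_T^{-1}\to N^j$. If $\Gamma$ has degree $d$, it is annihilated by $\prod_{j=0}^d(t\,d/dt-j)$. Thus $W_{d+1}$ is a constant linear combination of $W_0,\dots,W_d$, which forces $N^{d+1}=0$.

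\subsection{A filtration}\label{filtration}
Let $\fg$ be the Lie algebra generated by the $A_i$. Give $A_i$ the formal weight $i-D$, and give an iterated commutator the sum of the weights of its entries. For $m\in q^{-1}\Z$, let $\fg^m$ be the span of the iterated commutators (the $A_i$ included) of weight at least $m$. Then $[\fg^m,\fg^{m'}]\subset\fg^{m+m'}$, and the elements of $\fg^m$ have order at least $m$. In particular $\fg^m=0$ for large $m$, and $\fu=\fg^{1/q}$ is a Lie algebra of nilpotent matrices. Put $U=\exp\fu\subset G$.

Choose a basis $Z_1,\dots,Z_M$ of $\fg$ and numbers $m_\nu\in q^{-1}\Z$ such that each $\fg^m$ is spanned by the $Z_\nu$ with $m_\nu\ge m$. We order the basis so that $Z_1,\dots,Z_J$ span $\fu$ and $0<m_1\le\dots\le m_J$. For $T\ge1$ we use the rescaled basis $\{T^{m_\nu}Z_\nu\}$, and we let $|Z|_T$ be the largest modulus of a coordinate of $Z\in\fg$ in this basis. Put $\varepsilon=T^{-1/q}$. We record two facts.
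\begin{enumerate}
\item[(a)] In the rescaled basis, the structure constants of $\fg$ and the coordinates of $B_i:=T^{i-D}A_i$ are polynomials in $\varepsilon$.
\item[(b)] At $\varepsilon=0$ the structure constants define a Lie algebra which is generated by the values of the $B_i$.
\end{enumerate}
The first follows from $[\fg^m,\fg^{m'}]\subset\fg^{m+m'}$ and $A_i\in\fg^{i-D}$. For the second, the limit is the graded Lie algebra $\bigoplus\fg^m/\fg^{m+1/q}$, and each summand is spanned by the commutators of weight exactly $m$.

\subsection{Removing a factor}
Let $\fh$ be the Lie algebra generated by the $N_i$. It is the direct sum of its homogeneous parts $\fh_m$, and $\fh_m$ is spanned by the commutators of the $N_i$ of weight $m$. Therefore each element of $\fh_m$ equals $[Y]_m$ for some $Y\in\fg^m$. We prove the following lemma in the appendix.

\begin{lemma}\label{conjugation}
If $D>0$, there is $\bar Y=\sum_{m=1,2,\dots}\bar Y_m$, with $\bar Y_m\in\fh_m$, such that $e^{\bar Y}Ne^{-\bar Y}$ is strictly triangular in some basis of $\R^n$ consisting of homogeneous vectors.
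\end{lemma}

It matters that only integer degrees occur in $\bar Y$, since this keeps us within the class of polynomial curves.

\begin{proposition}\label{factor}
There is a factorisation
\begin{equation}\label{beta}
\Gamma(t)=\tilde\Gamma(t)\beta(t), \qquad \beta(t)=\exp\Bigl(\sum_{m=1,2,\dots}t^mY_m\Bigr), \quad Y_m\in\fg^m,
\end{equation}
in which $\tilde\Gamma$ is a polynomial curve in $G$ with $\tilde\Gamma(0)=I$, and either $\tilde\Gamma\equiv I$ or $D(\tilde\Gamma)<D(\Gamma)$.
\end{proposition}

\begin{proof}
If $D=0$ then $\fg=\fu$, so the Magnus series for $\log\Gamma(t)$ is finite. Its coefficient of $t^m$ is a combination of commutators of weight $m$, and we take $\beta=\Gamma$.

If $D>0$, choose $Y_m\in\fg^m$ with $[Y_m]_m=\bar Y_m$, and put $\tilde\Gamma=\Gamma\beta^{-1}$. The curve $\beta$ is polynomial, $\delta_T\beta(T)\delta_T^{-1}\to e^{\bar Y}$, and $\delta_T\,T\beta'(T)\,\delta_T^{-1}$ is bounded. Since
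\[
\tilde W \ := \ t\,\tilde\Gamma^{-1}\tilde\Gamma' \ = \ \beta W\beta^{-1}-t\beta'\beta^{-1},
\]
we obtain $T^{-D}\delta_T\tilde W(T)\delta_T^{-1}\to e^{\bar Y}Ne^{-\bar Y}$. Now pass to the basis given by Lemma \ref{conjugation}, in which $\delta_T$ is still diagonal. There $\tilde W$ satisfies \eqref{degrees}, with equality only at the non-zero entries of a strictly triangular matrix. Every cycle therefore contains an edge at which the inequality is strict. Summing around the cycle shows that its mean length is less than $D$.
\end{proof}

Slopes lie in $q^{-1}{\mathbb N}_0$ and Theorem \ref{main} is trivial for the constant curve. By induction, then, {\it we may assume that Theorem \ref{main} holds for $\tilde\Gamma$}.

\begin{remark}
For the curve \eqref{example} one finds $D=2$, $w_1-w_2=1$ and $N=\bigl(\begin{smallmatrix}-1&-1\\ 1&1\end{smallmatrix}\bigr)$, and $\beta$ can be taken to be the second factor in \eqref{example}.
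\end{remark}

\section{Oscillatory estimates}\label{oscillatory}

Both estimates in this section use the following sublevel set bound; see \cite{BG}.

{\bf The Remez inequality} {\it If $Q$ is a real polynomial of degree at most $e$ on a convex body ${\mathcal C}\subset\R^N$ and $Q\not\equiv0$, then for every $\kappa>0$,}
\[
|\{z\in{\mathcal C}:|Q(z)|\le\kappa\sup\nolimits_{\mathcal C}|Q|\}| \ \le \ C_{N,e}\,\kappa^{1/e}\,|{\mathcal C}| .
\]

\subsection{A smoothing estimate}
We keep the notation of Section \ref{reductions}. For a real function $\psi\in C_0^\infty(\R)$, put
\[
S_T \ = \ \int \psi(t/T)\,\pi(\Gamma(t))\,\frac{dt}{T}.
\]

\begin{proposition}\label{weyl}
There are $T_1\ge1$ and $0<\theta\le1/2$, depending only on $\Gamma$, such that
\[
\|S_T(\pi(e^Z)-1)\| \ \lesssim_\psi \ |Z|_T^{\,\theta}\qquad \text{for all } T\ge T_1 \text{ and } Z\in\fg .
\]
\end{proposition}

As in \cite{Ch} and \cite{RS}, the regularity comes from iterated convolution. The curve $\Gamma$ is unbounded in the rescaled coordinates, so we first cut it into pieces short enough to be bounded there.

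\begin{proof}
Let $h=T^{1-D}$ and fix $\phi\in C_0^\infty(\R)$ with $\phi\ge0$ and $\int\phi=1$. We have $S_T=\int F_\tau\,d\tau$, where
\[
F_\tau \ = \ \int\psi(\tau+T^{-D}s)\,\phi(s)\,\pi(\Gamma(T\tau+hs))\,ds
\]
vanishes for $\tau$ outside a fixed interval. By the Cauchy-Schwarz inequality, $\|S_Tv\|^2\lesssim\langle Pv,v\rangle$ with
\[
P=\int F_\tau^*F_\tau\,d\tau=\int_{\R^3}\Psi_1(z)\,\pi(\gamma(z))\,dz, \qquad \gamma(z)=\Gamma(T\tau+hs)^{-1}\Gamma(T\tau+hs').
\]
Here $z=(\tau,s,s')$, and $\Psi_1$ is supported in a fixed ball and bounded in $C^1$, uniformly in $T\ge1$. Since $P\ge0$, Jensen's inequality gives
\begin{equation}\label{jensen}
\|S_Tv\|^2 \ \lesssim \ \|P^Lv\|^{1/L}\,\|v\|^{2-1/L}
\end{equation}
for every integer $L\ge1$. We have $P^L=\int\Psi({\bf z})\pi(\gamma({\bf z}))\,d{\bf z}$, where ${\bf z}=(z_1,\dots,z_L)$, $\Psi({\bf z})=\prod\Psi_1(z_l)$ and $\gamma({\bf z})=\gamma(z_1)\cdots\gamma(z_L)$.

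Next we compute derivatives. The choice of $h$ gives
\[
\gamma(z)^{-1}\partial_{s'}\gamma(z) \ = \ B(y) \ := \ \sum_i y^{i-1}B_i, \qquad y=\tau+T^{-D}s' .
\]
Hence $R(z)=\Ad(\gamma(z))^{-1}$ solves $\partial_{s'}R=-\ad(B(y))R$, with $R=I$ when $s'=s$. In particular it preserves $\fg$. In the rescaled basis, its entries are polynomials in $z$ whose coefficients are Laurent polynomials in $\varepsilon$. By (a) and the differential equation they remain bounded as $\varepsilon\to0$, so they are polynomials in $(z,\varepsilon)$. At $\varepsilon=0$ they satisfy the same differential equation in the limiting Lie algebra. It follows that
\[
V_l \ := \ \gamma({\bf z})^{-1}\partial_{s_l'}\gamma({\bf z}) \ = \ R(z_L)\cdots R(z_{l+1})B(y_l)
\]
has coordinates which are polynomials in $({\bf z},\varepsilon)$.

We claim that for some $L$ and ${\bf z}$, the vectors $V_1,\dots,V_L$ span $\R^M$ when $\varepsilon=0$. At $\varepsilon=0$, consider the span of the vectors $V_1$ as both $L$ and ${\bf z}$ vary. It contains every $B(y)$ and is invariant under every $R(z)$. Differentiating at $s'=s$, we see that it is invariant under every $\ad B(y)$. Thus it contains the $B_i$ and is invariant under the $\ad B_i$, and by (b) it is all of $\R^M$.

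Now suppose that $V_1,\dots,V_L$ span a proper subspace. Inserting further variables before $z_1$ leaves these vectors unchanged. It also allows us to add the image under the invertible map $R(z_L)\cdots R(z_1)$ of any member of the spanning family just described, and one of these images lies outside the subspace. The claim follows after at most $M$ steps.

Fix such an $L$ and indices $l_1,\dots,l_M$ for which $Q({\bf z},\varepsilon)=\det(V_{l_1},\dots,V_{l_M})$ does not vanish identically at $\varepsilon=0$. By the Remez inequality there are $T_1$ and $c>0$ such that, for $T\ge T_1$ and $0<\kappa\le1$, the part of the support of $\Psi$ where $|Q|\le2\kappa$ has measure $O(\kappa^c)$.

Let $|Z|_T\le1$. Cramer's rule gives $QZ=\sum_ac_aV_{l_a}$, where the $c_a$ are polynomials in ${\bf z}$ with bounded degrees and coefficients. So for a smooth vector $v$,
\[
\pi(\gamma({\bf z}))\,d\pi(Z)v \ = \ Q^{-1}\sum_a c_a\,\partial_{s'_{l_a}}\bigl[\pi(\gamma({\bf z}))v\bigr].
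\]
Let $\chi$ be smooth, equal to $0$ on $[-1,1]$ and equal to $1$ outside $[-2,2]$. An integration by parts shows that
\[
\Bigl\|\int\Psi\,\chi(Q/\kappa)\,\pi(\gamma({\bf z}))\,d\pi(Z)v\,d{\bf z}\Bigr\| \ \lesssim \ \kappa^{-2}\|v\| .
\]
We apply this to $\pi(e^{\sigma'Z})v$ and integrate over $0\le\sigma'\le\sigma$. Estimating the term containing $1-\chi$ trivially, we arrive at
\[
\|P^L(\pi(e^{\sigma Z})-1)\| \ \lesssim \ \kappa^c+\sigma\kappa^{-2}, \qquad 0<\sigma\le1 .
\]
Taking $\kappa=\sigma^{1/3}$ and using \eqref{jensen} proves the proposition when the element of $\fg$ has $|\cdot|_T$ norm at most $1$. Otherwise it is trivial.
\end{proof}

\subsection{A uniform bound for the regular representation}
Now let $k$ be arbitrary, and let $\mu_r$ be the image under $\Gamma$ of normalised Lebesgue measure on $B_r$.

\begin{proposition}\label{radius}
There is $\epsilon=\epsilon(n,k,d)>0$ such that $\|\lambda(\mu_r)\|\lesssim\rho(r)^{-\epsilon}$.
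\end{proposition}

The proof combines the joint spectral radius of Rota and Strang \cite{RoS} (see also \cite{Bo}) with an expansion property in exterior powers, of the kind used by Eskin and Margulis \cite{EM}.

\begin{proof}
We may assume that $\rho=\rho(r)\ge2$. After conjugating $G$ and $\Gamma$, we may also assume that $\|\Gamma(t)\|\le3\rho$ on $B_r$. Write $g_l=\Gamma(t_1)\cdots\Gamma(t_l)$ with $t_i\in B_r$, and let $\Sigma=\sup\|g_n\|$. For the norm
\[
|v|_* \ = \ \max_{0\le l<n}\Sigma^{-l/n}\sup\|vg_l\|
\]
on row vectors, each $\Gamma(t)$ with $t\in B_r$ has operator norm at most $\Sigma^{1/n}$. By John's theorem this norm is within a factor $\sqrt n$ of a euclidean one. Hence $\rho-1\le\sqrt n\,\Sigma^{1/n}$, and so $\Sigma\gtrsim\rho^n$.

Let $\Phi_i(x)$ be the $i$-dimensional volume spanned by the first $i$ rows of $x$, and let $\Phi=\Phi_1\cdots\Phi_n$. We claim that for every orthogonal matrix $o$,
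\begin{equation}\label{expand}
\Lambda \ := \ \max_{l\le n}\,\sup\,\Phi(og_l) \ \gtrsim \ \rho^{1/(2n)} .
\end{equation}
The polynomials $\Phi_i(og_l)^2$ equal $1$ at the origin. By the Remez inequality there is a point of $B_r^n$ at which $\|g_n\|\gtrsim\Sigma$ and $\Phi_i(og_l)\gtrsim1$ for all $i$ and $l$. At this point we also have $\Phi_i(og_l)\lesssim\Lambda$.

Put $o_0=o$ and write $o_{l-1}\Gamma(t_l)=L_lo_l$, with $o_l$ orthogonal and $L_l$ lower triangular with positive diagonal. Then $\|L_l\|\le3\rho$ and $og_l=L_1\cdots L_lo_l$. So $\Phi_i(og_l)$ is the product of the first $i$ diagonal entries of $L_1\cdots L_l$. Taking ratios, we see that each diagonal entry of each $L_l$ is $O(\Lambda^2)$. An entry of $L_1\cdots L_n$ is a sum of boundedly many products of $n$ entries, of which at most $n-1$ are off the diagonal. Therefore
\[
\rho^n \ \lesssim \ \|g_n\| \ \lesssim \ \Lambda^{2n}\rho^{n-1},
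\]
which is \eqref{expand}.

Let $\nu$ be the distribution of
\[
g \ = \ \Gamma(t_1)^{-1}\Gamma(t_2)\cdots\Gamma(t_{2n-1})^{-1}\Gamma(t_{2n})
\]
for independent $t_i$, uniform in $B_r$. This measure is symmetric, and $\lambda(\nu)=(\lambda(\mu_r)^*\lambda(\mu_r))^n$. If $x\in G$ is written as a lower triangular matrix times an orthogonal matrix $o$, then $\Phi(xg)=\Phi(x)\Phi(og)$. The function $\Phi(og)^2$ is a polynomial of bounded degree in the $t_i$. Its supremum is at least $\Lambda^2$, as one sees by setting some of the variables equal to zero. By \eqref{expand} and the Remez inequality,
\[
\nu\{g:\Phi(xg)\le\Phi(x)\} \ \lesssim \ \rho^{-c}
\]
for some $c>0$, uniformly in $x$. The map $(x,g)\mapsto(xg,g^{-1})$ preserves $dx\,d\nu(g)$. Hence, by the Cauchy-Schwarz inequality,
\[
\langle\lambda(\nu)f,f\rangle \ \le \ 2\iint_{\Phi(xg)\le\Phi(x)}|f(x)|\,|f(xg)|\,d\nu(g)\,dx \ \lesssim \ \rho^{-c/2}\|f\|^2 .
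\]
As $\lambda(\nu)\ge0$ has norm $\|\lambda(\mu_r)\|^{2n}$, the proposition follows.
\end{proof}

\section{The proof of Theorem \ref{main} -- the main steps}\label{steps}

In this section we prove \eqref{max}. We use the notation of Section \ref{reductions}, and let $M_\Gamma$ involve only the scales $r\ge1$. Take $\psi\ge{\bf 1}_{[-1,1]}$ supported in $[-2,2]$, and fix $j_1$ with $2^{j_1}\ge T_1$. For $f\ge0$,
\[
M_\Gamma f \ \lesssim \ \sup_{j\ge j_1}S_{2^j}f .
\]
For $1\le\nu\le J$, let $M_\nu$ be the two-sided ergodic maximal operator of the flow $\sigma\mapsto e^{\sigma Z_\nu}$. It is bounded on $L^p$ for $p>1$. With $\phi$ as in Section \ref{oscillatory}, put
\[
\Theta^\nu_T=\int\phi(\sigma)\,\pi(e^{\sigma T^{m_\nu}Z_\nu})\,d\sigma \qquad{\rm and}\qquad \Theta_T=\Theta_T^1\cdots\Theta^J_T .
\]
We decompose
\begin{equation}\label{split}
S_T \ = \ S_T\Theta_T \ + \ \sum_{\nu=1}^J S_T\Theta^1_T\cdots\Theta_T^{\nu-1}(1-\Theta^\nu_T).
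\end{equation}

\subsection{The main term}
Since $m_1\le\dots\le m_J$, the span of $Z_\nu,\dots,Z_J$ is an ideal in $\fu$ for each $\nu$. Consequently
\[
u_T(\sigma) \ = \ e^{\sigma_1T^{m_1}Z_1}\cdots e^{\sigma_JT^{m_J}Z_J}, \qquad \sigma\in\R^J,
\]
defines global coordinates on $U$, in which Lebesgue measure is a Haar measure. By (a), the group law and the exponential map are given in these coordinates by polynomials whose coefficients are bounded for $T\ge1$.

By \eqref{beta}, $|\log\beta(t)|_T\lesssim1$ when $|t|\le2T$, so $\beta(t)$ has bounded coordinates. For such $t$ and $f\ge0$ we deduce
\[
\pi(\beta(t))\Theta_Tf \ \lesssim \ \int_{|\sigma|\le C}\pi(u_T(\sigma))f\,d\sigma \ \lesssim \ M_1\cdots M_Jf .
\]
The right side does not depend on $t$ or $T$. Since $\pi(\Gamma)=\pi(\tilde\Gamma)\pi(\beta)$,
\[
\sup_{T\ge1}S_T\Theta_Tf \ \lesssim \ M_{\tilde\Gamma}(M_1\cdots M_Jf).
\]
By the inductive hypothesis this is bounded on $L^p$ for every $p>1$.

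\subsection{The error terms on $L^2$}
Fix $\nu\le J$ and write $m=m_\nu>0$. For $T=2^j$ put $R_j=S_T\Theta^1_T\cdots\Theta^{\nu-1}_T$. If $u=u_T(\sigma)$ with $\sigma$ bounded, then $|\Ad(u)Z|_T\lesssim|Z|_T$ by (a). Also
\[
\pi(u)(\pi(e^Z)-1) \ = \ (\pi(e^{\Ad(u)Z})-1)\pi(u).
\]
So Proposition \ref{weyl} gives
\begin{equation}\label{Rj}
\|R_j(\pi(e^{\sigma Z_\nu})-1)\| \ \lesssim \ (|\sigma|\,2^{-mj})^\theta, \qquad \sigma\in\R .
\end{equation}

Write $\pi(e^{\sigma Z_\nu})=\int e^{i\sigma\xi}\,dE(\xi)$, and for $a\in\Z$ let $E_a$ be the spectral projection onto $2^a\le|\xi|<2^{a+1}$. On this set $|e^{i2^{-a}\xi}-1|\gtrsim1$, so \eqref{Rj} implies
\[
\|R_jE_a\| \ \lesssim \ 2^{-\theta(a+mj)} .
\]
Let $\hat\phi(\xi)=\int\phi(\sigma)e^{i\sigma\xi}d\sigma$, and expand $1-\Theta^\nu_T=\sum_{l\ge0}\Delta_{j,l}$, where $\Delta_{j,l}$ has spectral multiplier
\[
\hat\phi(2^{mj-l-1}\xi)-\hat\phi(2^{mj-l}\xi).
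\]
This vanishes at $\xi=0$ and is $O(2^{-|a+mj-l|})$ on the $a$th dyadic block. As $\theta\le1/2$,
\[
\|R_j\Delta_{j,l}f\| \ \lesssim \ 2^{-\theta l}\sum_a2^{-|a+mj-l|/2}\,\|E_af\| .
\]
By Schur's test, the square function ${\mathcal G}_lf=\bigl(\sum_{j\ge j_1}|R_j\Delta_{j,l}f|^2\bigr)^{1/2}$ satisfies
\begin{equation}\label{L2}
\|{\mathcal G}_lf\|_{L^2} \ \lesssim \ 2^{-\theta l}\,\|f\|_{L^2}.
\end{equation}
The supremum over $j$ of the $\nu$th error term in \eqref{split} is at most $\sum_l{\mathcal G}_lf$. Thus $M_\Gamma$ is bounded on $L^2$, and by interpolation on $L^p$ for $p\ge2$.

\subsection{The range $1<p<2$}
We use the bootstrapping argument of \cite{NSW} and \cite{DR}. Suppose that $M_\Gamma$ is bounded on $L^{p_1}$ for some $1<p_1\le2$. Since
\[
\sup_j|R_jf_j| \ \lesssim \ M_\Gamma M_1\cdots M_{\nu-1}\bigl(\sup_j|f_j|\bigr),
\]
the map $(f_j)\mapsto(R_jf_j)$ is bounded on $L^{p_1}(\ell^\infty)$. It is trivially bounded on $L^1(\ell^1)$. Hence it is bounded on $L^{p_2}(\ell^2)$, where $1/p_2=1/2+1/(2p_1)$.

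The Littlewood-Paley inequality on $\R$, transferred to the flow $e^{\sigma Z_\nu}$, gives
\[
\Bigl\|\Bigl(\sum_j|\Delta_{j,l}f|^2\Bigr)^{1/2}\Bigr\|_{L^{p_2}} \ \lesssim \ \|f\|_{L^{p_2}}
\]
uniformly in $l$. So the ${\mathcal G}_l$ are uniformly bounded on $L^{p_2}$. Interpolating with \eqref{L2}, we find that their $L^p$ norms decay geometrically in $l$ for $p_2<p\le2$. Thus $M_\Gamma$ is bounded on $L^p$ for $p>p_2$. Starting from $p_1=2$ and iterating, we reach every $p>1$. This proves \eqref{max}.

\section{The conclusion of the proof of Theorem \ref{main}}

By \eqref{max} it is enough to prove almost everywhere convergence, and to identify the limit, for $f\in L^2$. Indeed $L^2\cap L^p$ is dense in $L^p$, and norm convergence then follows by dominated convergence.

Let $E_U$ be the orthogonal projection onto the $U$-invariant functions. Its kernel is the closed span of the functions
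\[
f=(\pi(e^Z)-1)v, \qquad Z\in\fu, \ \ v\in L^2\cap L^\infty .
\]
For a fixed $Z\in\fu$ we have $|Z|_T\lesssim T^{-1/q}$, so $\|S_Tf\|\lesssim T^{-\theta/q}$ by Proposition \ref{weyl}. Given $\kappa>0$, choose $\psi$ with $\|\psi-{\bf 1}_{[0,1]}\|_{L^1}\le\kappa$. Then $S_Tf\to0$ almost everywhere along the sequence $T=(1+\kappa)^j$, and consequently
\[
\limsup_{T\to\infty}|{\mathcal A}^\Gamma_Tf| \ \le \ 3\kappa\,\|f\|_{L^\infty}
\]
almost everywhere. Letting $\kappa\to0$ and using \eqref{max}, we conclude that ${\mathcal A}^\Gamma_Tf\to0$ almost everywhere for all $f$ in the kernel of $E_U$.

If $f$ is $U$-invariant, then ${\mathcal A}_T^\Gamma f={\mathcal A}_T^{\tilde\Gamma}f$ by \eqref{beta}. So the inductive hypothesis shows that ${\mathcal A}^\Gamma_Tf\to E_{\tilde\Gamma}E_Uf$ almost everywhere, for every $f\in L^2$.

It remains to check that $E_{\tilde\Gamma}E_U=E_\Gamma$. Let $G_0$ be the connected Lie subgroup with Lie algebra $\fg$. It contains $U$ and the curves $\Gamma$ and $\tilde\Gamma$. A vector fixed by every $\Gamma(t)$ is fixed by $G_0$, because the Lie algebra of its stabiliser contains the $A_i$.

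We use Moore's form of the Mautner phenomenon \cite{Mo}. Let $Z\in\fg$, and let ${\mathfrak n}$ be the smallest ideal such that $\Ad(e^{\R Z})$ acts on $\fg/{\mathfrak n}$ with compact closure. Then, in any unitary representation of $G_0$, a vector fixed by $e^{\R Z}$ is fixed by $\exp{\mathfrak n}$.

For $Z\in\fu$ the operator $\ad Z$ is nilpotent. Hence $[Z,\fg]\subset{\mathfrak n}$, and ${\mathfrak n}+\R Z$ is an ideal. So the vectors fixed by $e^{\R Z}$ are exactly those fixed by a normal subgroup of $G_0$. It follows that $E_U$ commutes with $\pi(G_0)$, and therefore with $E_{\tilde\Gamma}$. The product $E_{\tilde\Gamma}E_U$ is thus the projection onto the vectors fixed by both $U$ and $\tilde\Gamma$. By \eqref{beta} and the remarks on $G_0$, these are precisely the vectors fixed by $\Gamma$. Theorem \ref{main} is proved.

\section{The conclusion of the proof of Theorem \ref{uniform}}

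We first pass from $\lambda$ to $\pi_0$ by Nevo's spectral transfer argument \cite{N}. Let $\omega$ be a measure on $G$ with $|\omega|\lesssim\mu_r$, and let $\nu_1$ be the distribution of $\Gamma(t_1)^{-1}\Gamma(t_2)$ for independent $t_1,t_2$, uniform in $B_r$. The function $|\langle\pi_0(g)v,v\rangle|^{2\ell}$ is a matrix coefficient of $(\pi_0\otimes\overline{\pi_0})^{\otimes\ell}$. Therefore, by H\"older's inequality,
\[
\|\pi_0(\omega)v\|^2 \ \lesssim \ \Bigl(\int|\langle\pi_0(g)v,v\rangle|^{2\ell}\,d\nu_1(g)\Bigr)^{1/(2\ell)} \ \le \ \|\lambda(\nu_1)\|^{1/(2\ell)}\,\|v\|^2 .
\]
Since $\|\lambda(\nu_1)\|=\|\lambda(\mu_r)\|^2$, Proposition \ref{radius} gives
\begin{equation}\label{transfer}
\|\pi_0(\omega)\| \ \lesssim \ \rho(r)^{-\epsilon/(2\ell)} .
\end{equation}

Let $j_0$ be the least integer with $\rho(2^{j_0})\ge\rho_0$, and let $j_0=\infty$ if there is none. Any finite set of dyadic scales $2^j$ with $j<j_0$ is handled by Proposition \ref{local}, with a uniform bound.

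For $j\ge j_0$ we have $\rho(2^j)\gtrsim2^{j-j_0}$ by \eqref{growth}. Let $H_j$ be the operator coming from the $j$th term of \eqref{kernel}, and let $E_G$ be the orthogonal projection onto the $G$-invariant functions. This projection lies in the strongly closed convex hull of $\pi(G)$, so it is a contraction for every $L^p$ norm.

The operators $H_j$ and $\pi(\mu_{2^j})-E_G$ annihilate invariant functions. By \eqref{transfer}, their $L^2$ norms are $O(2^{-\epsilon(j-j_0)/(2\ell)})$. They are also uniformly bounded for the $L^1$ and $L^\infty$ norms. Interpolation gives
\[
\sum_{j\ge j_0}\Bigl(\|H_j\|_{L^p\to L^p}+\|\pi(\mu_{2^j})-E_G\|_{L^p\to L^p}\Bigr) \ \lesssim \ 1 .
\]
This bounds the remaining part of $H_{\Gamma,K}$. It also bounds the remaining part of $M_\Gamma$, because
\[
\sup_{j\ge j_0}\pi(\mu_{2^j})|f| \ \le \ E_G|f|+\sum_{j\ge j_0}\bigl|(\pi(\mu_{2^j})-E_G)|f|\bigr| .
\]
Theorem \ref{uniform} is proved.

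\section{Appendix - proof of Lemma \ref{conjugation}}

It suffices to find $\bar Y$ such that the homogeneous components of $e^{\bar Y}Ne^{-\bar Y}$ generate a nilpotent associative algebra ${\mathcal R}$. For then the subspaces ${\mathcal R}^j\R^n$ are graded, and we can take a homogeneous basis adapted to them.

Let $w={\rm diag}(w_a)$ be the grading operator. It normalises $\fh$, so ${\mathfrak l}=\fh+\R w$ is a Lie algebra. Let $V$ be the direct sum of the quotients in a composition series of $\R^n$ as an ${\mathfrak l}$-module. An algebra generated by elements of $\fh$ is nilpotent on $\R^n$ as soon as it is nilpotent on $V$. Moreover, homogeneous elements of the image of $\fh$ in ${\mathfrak{gl}}(V)$ lift to homogeneous elements of $\fh$. So we may replace all our matrices by their images in ${\mathfrak{gl}}(V)$, and we keep the same names.

Now ${\mathfrak l}$ acts completely reducibly. Hence ${\mathfrak l}=\fs\oplus{\mathfrak z}$, where $\fs=[{\mathfrak l},{\mathfrak l}]\subset\fh$ is semisimple and the centre ${\mathfrak z}$ consists of semisimple matrices. Write $N=N_\fs+N_{\mathfrak z}$. Since $N$ is nilpotent, $N_\fs=N-N_{\mathfrak z}$ is the Jordan decomposition of $N_\fs$. As $\fs$ contains the Jordan components of its elements, $N_{\mathfrak z}=0$ and $N\in\fs$. If $N=0$ we take $\bar Y=0$, so assume that $N\neq0$.

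Let $z$ be the component of $w$ in $\fs$. The grading $\fs=\bigoplus\fs_m$ is the eigenspace decomposition of $\ad z$, and $z$ is diagonalisable on $V$ with rational eigenvalues. Put
\[
\fs^{(c)} \ = \ \bigoplus_{m\in c+\Z}\fs_m .
\]
Because the exponents $i$ in $W$ are integers, $N\in\fs^{(-D)}$.

By the Jacobson-Morozov theorem there is $h\in[N,\fs]$ with $[h,N]=2N$. Both properties persist when $h$ is replaced by its component in $\fs^{(0)}$, and we make this replacement. By Morozov's lemma, $h$ is then the neutral element of an ${\mathfrak{sl}}_2$-triple. In particular it is diagonalisable with integer eigenvalues.

The subalgebra $\fs^{(0)}$ contains $z$ and $h$. It is the Lie algebra of a connected reductive real algebraic group ${\bf K}$, namely the identity component of the centraliser of the finite order element $e^{2\pi iz}$ in the semisimple group with Lie algebra $\fs$. Let ${\bf P}_z$ and ${\bf P}_h$ be the parabolic subgroups of ${\bf K}$ defined by the non-negative eigenspaces of $\ad z$ and $\ad h$. We use two standard facts from \cite{BT}.
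\begin{itemize}
\item The intersection of two real parabolic subgroups of ${\bf K}$ contains a maximal $\R$-split torus of ${\bf K}$.
\item The maximal $\R$-split tori of a real parabolic subgroup are conjugate under its real points.
\end{itemize}

Let ${\mathfrak a}$ be the Lie algebra of a maximal split torus in ${\bf P}_z\cap{\bf P}_h$. By the second fact, some ${\bf P}_z(\R)$-conjugate of $z$ lies in ${\mathfrak a}$. The centraliser of $z$ is a Levi factor of ${\bf P}_z$, so the conjugating element can be taken in the unipotent radical. Thus
\[
\Ad(e^{-\bar Y})z\in{\mathfrak a} \qquad\text{for some}\quad \bar Y\in\bigoplus_{m=1,2,\dots}\fs_m .
\]
In the same way $h'=\Ad(u)h\in{\mathfrak a}$ for some $u\in{\bf P}_h(\R)$. The sum of the positive eigenspaces of $\ad h$ on $\fs$ contains $N$ and is preserved by $\Ad(u)$. So it is also the sum of the positive eigenspaces of $\ad h'$.

Finally put $h''=\Ad(e^{\bar Y})h'$. This commutes with $z$, since ${\mathfrak a}$ is abelian, and $e^{\bar Y}Ne^{-\bar Y}$ lies in the sum of the positive eigenspaces of $\ad h''$. That sum is invariant under $\ad z$, so it contains every homogeneous component of $e^{\bar Y}Ne^{-\bar Y}$. These components therefore strictly raise the eigenvalues of $h''$ on $V$, and they generate a nilpotent associative algebra. This proves Lemma \ref{conjugation}.

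\end{document}
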